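\documentclass[reqno]{amsart}
\usepackage{amssymb,booktabs,a4wide,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dA}{\mathsf{A}}
\newcommand{\dD}{\mathsf{D}}
\newcommand{\dE}{\mathsf{E}}
\newcommand{\dX}{\mathsf{X}}
\newcommand{\dY}{\mathsf{Y}}
\newcommand{\ADE}{\mathsf{ADE}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\tht}{\vartheta}
\DeclareMathOperator{\val}{val}
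\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}

\title[Charts of Lagrangian fillings]{Charts of Lagrangian fillings for Legendrian links of finite or acyclic type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Legendrian link, Lagrangian filling, Cluster algebra, Theta function}

\begin{document}

\begin{abstract}
We prove that every exact embedded Lagrangian filling of a Legendrian link of type $\ADE$ induces a cluster chart. Hence these links have exactly as many fillings as seeds, if fillings are compared through their sheaves of microlocal rank one. The same holds for all positive braid links of acyclic type. We also show that an exact Lagrangian cobordism between two links of type $\ADE$ exists if and only if the first Dynkin diagram is a subdiagram of the second. The proofs use theta functions to classify all open tori in the relevant cluster varieties.
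\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Backgrounds}
Exact Lagrangian fillings of a Legendrian link are usually told apart by the augmentations or the constructible sheaves that they induce \cite{EHK,STWZ}. For the Legendrian closure $\lambda_\beta$ of a positive braid $\beta$, these objects form an affine variety $X_\beta$ whose coordinate ring is a cluster algebra \cite{SW,GSW,CW}. The rank one local systems on a filling $L$ sweep out an open algebraic torus $T_L\subset X_\beta$. We call it the \emph{chart} of $L$. It depends only on the Hamiltonian isotopy class of $L$. Each seed of the cluster algebra also determines an open torus in $X_\beta$, its \emph{cluster torus}.

Casals conjectured that fillings are classified by seeds, and in particular that a link of type $\ADE$ has exactly as many fillings as seeds; see \cite[Conjecture~5.1]{Cas22} and \cite[Conjectures~A and~B]{Cas26}. In terms of charts, the conjecture has three parts.
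\begin{enumerate}
\item[(a)] Every cluster torus is the chart of a filling.
\item[(b)] The chart of every filling is a cluster torus.
\item[(c)] Fillings with the same chart are Hamiltonian isotopic.
\end{enumerate}

Part (a) gives the lower bound on the number of fillings. It was established in the following steps.
\begin{enumerate}
\item Type $\dA$, by pinching sequences and by alternating Legendrians \cite{EHK,Pan,STWZ}.
\item Type $\dD$ by Hughes \cite{Hug}, and all types $\ADE$ by An, Bae and Lee \cite{ABL}, who later added the affine types \cite{ABL2}. These works use Legendrian weaves.
\item All positive braids, by Casals and Gao \cite{CG}, using quivers with potential.
\end{enumerate}

The upper bound needs (b) and (c), which concern fillings that come with no construction. Fillings have been classified for the unknot by Eliashberg and Polterovich \cite{EP}, and for the Hopf link, of type $\dA_1$, by Thomson \cite{Tho}. For the other links of type $\ADE$, as far as we know, (b) has been proved only for fillings built from pinching sequences, weaves or disk surgeries \cite{GSW,CW,CG}.

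\subsection{The results}
Our main result is part (b) for all links of type $\ADE$ and for a large class of links of infinite type. Fillings and cobordisms are always embedded, exact, oriented and of Maslov class zero; see \S\ref{sec:setup}. They need not be decomposable or regular, and they need not have compressing disks. Call two fillings \emph{sheaf equivalent} if they have the same chart.

\begin{theorem}[Theorem~\ref{thm:ADE}]
The chart of any filling of a Legendrian link of type $\ADE$ is a cluster torus. The number of fillings up to sheaf equivalence is equal to the number of seeds.
\end{theorem}

Thus the lower bound of \cite{ABL} is attained up to sheaf equivalence. For example, the trefoil has exactly $5$ classes of fillings, and the $(3,5)$-torus knot has exactly $25080$.

A quiver is \emph{mutation acyclic} if it is mutation equivalent to a quiver without oriented cycles. It is \emph{$g$-dense} if its $g$-vector fan is dense. Dynkin quivers have both properties. Let $\cQ_\beta$ be the mutable part of the quiver of $X_\beta$.

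\begin{theorem}[Theorem~\ref{thm:fillings}]
If $\cQ_\beta$ is mutation acyclic or $g$-dense, then taking charts gives a bijection from the sheaf equivalence classes of fillings of $\lambda_\beta$ to the seeds.
\end{theorem}

This covers all the tripod links $\lambda(a,b,c)$ of \cite{ABL}, including the wild ones, as well as the $(3,6)$- and $(4,4)$-torus links. Both theorems come from a statement about cluster varieties.

\begin{theorem}[Theorem~\ref{thm:tori}]
Let $X$ be a smooth factorial affine cluster variety of full rank with a theta basis. If its quiver is mutation acyclic or $g$-dense, then every Zariski open algebraic torus in $X$ is a cluster torus.
\end{theorem}

The idea is as follows. An open torus $T\subset X$ carries the same logarithmic volume form as the cluster tori, so it has the same toric valuations. Theta functions do not cancel with respect to these valuations. This forces each monomial on $T$ that is regular on $X$ to be a single theta function. We obtain an open cone on which theta functions multiply like monomials. Such a cone cannot meet a wall of the scattering diagram, and under our hypothesis it must then meet the cluster complex.

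The description of toric valuations through the volume form is due to Gross, Hacking and Keel \cite{GHK}. Theta functions were constructed by Gross, Hacking, Keel and Kontsevich \cite{GHKK}, who showed that regular monomials on \emph{cluster} tori are theta functions and conjectured the absence of cancellation. That conjecture was proved by Cheung, Magee, Mandel and Muller \cite{CMMM}. We include a direct proof in finite type. Related results are the intrinsic construction of theta functions by Keel and Yu \cite{KY}, and the comparison of toric models of log Calabi--Yau surfaces by Hacking and Keating \cite{HK}.

The classification of open tori also settles an existence question in which no equivalence relation appears.

\begin{theorem}[Theorem~\ref{thm:cobADE}]
Let $\dX$ and $\dY$ be Dynkin diagrams of type $\ADE$. There is an exact Lagrangian cobordism from $\lambda(\dX)$ to $\lambda(\dY)$ if and only if $\dX$ is isomorphic to a full subdiagram of $\dY$.
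\end{theorem}

So the Lagrangian cobordism relation among these links is the adjacency relation among simple singularities. The ``if'' part is standard, and the compatibility of pinching cobordisms with cluster structures goes back to \cite{GSW}. The new point is the obstruction, which holds for arbitrary cobordisms.

We do not prove part (c), so the count up to Hamiltonian isotopy remains open. For the links above, the conjecture is now equivalent to (c). For the remaining positive braids, we reduce (b) to a question on scattering diagrams (Corollary~\ref{cor:general}).

\section{Legendrians and moduli of sheaves}

\subsection{Geometric setup}\label{sec:setup}
Let $\beta=\sigma_{i_1}\cdots\sigma_{i_\ell}$ be a positive braid word on $N$ strands in which every generator occurs. Let $\lambda_\beta\subset(\R^3,\xi_{\rm st})$ be its rainbow closure, which we call a \emph{positive braid link}. We have $\tb(\lambda_\beta)=\ell-N$. We use the Maslov potential for which all crossings of $\beta$ have degree zero.

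A \emph{cobordism} from $\lambda_-$ to $\lambda_+$ is an embedded oriented exact Lagrangian surface $C$ in the symplectization of $\R^3$, cylindrical over $\lambda_\pm$ at the two ends, whose primitive is constant at each end. We require that its Maslov class vanishes and that it carries a Maslov potential extending those of $\lambda_\pm$. This is the usual setting in which $C$ acts on graded sheaves. A \emph{filling} is a cobordism with $\lambda_-=\varnothing$. By \cite{Cha},
\begin{equation}\label{eq:tb}
\tb(\lambda_+)-\tb(\lambda_-)=-\chi(C).
\end{equation}

If $\lambda_-$ is empty or a positive braid link, then \emph{every component of $C$ meets $\lambda_+$}. Indeed, a sublink of $\lambda_-$ is the rainbow closure of a positive braid, so it is fillable. A component missing $\lambda_+$ would therefore give a closed exact Lagrangian in $\R^4$, contrary to Gromov's theorem \cite{Gro}.

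\subsection{Moduli spaces}
Let $\ft\subset\lambda$ be a finite set meeting every component. Denote by $X(\lambda,\ft)$ the moduli space of compactly supported sheaves on $\R^2$ with singular support in $\lambda$ and of microlocal rank one, together with trivializations of the microstalks at $\ft$. A trivialization at an additional point $p$ can be compared with one transported along $\lambda$ from $\ft$. Hence
\begin{equation}\label{eq:points}
X(\lambda,\ft\cup\{p\})\cong X(\lambda,\ft)\times\C^*.
\end{equation}
Such torus factors change neither the set of seeds nor the comparison of charts. We put one marked point on each strand of $\beta$ and write $X_\beta=X(\lambda_\beta,\ft)$.

Let $B_i(z)$ be the $N\times N$ identity matrix with the block in rows and columns $i,i+1$ replaced by $\left(\begin{smallmatrix}z&-1\\1&0\end{smallmatrix}\right)$.

\begin{theorem}[\cite{SW,GSW,CW,CGGLSS}]\label{thm:Xbeta}
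The space $X_\beta$ is isomorphic to the open subset of $\C^\ell$ on which all leading principal minors of $B_{i_1}(z_1)\cdots B_{i_\ell}(z_\ell)$ are nonzero. Its coordinate ring is an upper cluster algebra with invertible frozen variables, whose mutable quiver $\cQ_\beta$ is the brick quiver of $\beta$. The exchange matrix has full rank, and the theta functions form a basis.
\end{theorem}

In particular $X_\beta$ is smooth and factorial, of dimension $\tb(\lambda_\beta)+|\ft|$.

\subsection{Charts of fillings and cobordisms}
We use the cobordism functor of Li. For fillings, see also \cite{JT,STWZ}.

\begin{theorem}[{\cite[Theorem~1.1]{Li}}]\label{thm:Li}
A cobordism $C$ from $\lambda_-$ to $\lambda_+$ induces a fully faithful functor
\[
\Phi_C\colon \Sh_{\lambda_-}\times_{\Loc(\lambda_-)}\Loc(C)\longrightarrow\Sh_{\lambda_+},
\]
which is invariant under compactly supported Hamiltonian isotopy.
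\end{theorem}

By its construction, $\Phi_C$ preserves compact support, and the microlocal monodromy of $\Phi_C(\mathcal F,\mathcal E)$ is $\mathcal E|_{\lambda_+}$. It is adjoint to a functor between the categories of compact objects, so it induces a morphism of moduli spaces. The first part of the next proposition is well known \cite{STWZ,CW,CG}.

\begin{proposition}\label{prop:open}
\begin{enumerate}
\item A filling $L$ of $\lambda_\beta$ induces an open immersion of the torus $H^1(L,\ft;\C^*)$ into $X_\beta$.
\item A cobordism from $\lambda_{\beta_-}$ to $\lambda_{\beta_+}$ induces an open immersion
\[
X_{\beta_-}\times(\C^*)^k\longrightarrow X_{\beta_+}\times(\C^*)^j
\]
for some $j,k\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $C$ be the cobordism, with $\lambda_-$ possibly empty. Let $Y$ be the moduli space of rank one objects in the source of $\Phi_C$, with trivializations of the local system at the marked points $\ft\subset\lambda_+$. Choose a set $\ft_-$ with one point on each component of $\lambda_-$, and join each of these points to $\ft$ by a path in $C$. Transporting trivializations along the paths gives
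\[
Y\cong X(\lambda_-,\ft_-)\times_{H^1(\lambda_-;\C^*)}H^1(C,\ft;\C^*).
\]
Since every component of $C$ meets $\lambda_+$, the map $H_1(\lambda_-)\to H_1(C,\ft)$ is split injective. So $Y$ is the product of $X(\lambda_-,\ft_-)$ and a torus. It is smooth and irreducible, and by \eqref{eq:tb}
\[
\dim Y=\tb(\lambda_-)-\chi(C)+|\ft|=\tb(\lambda_+)+|\ft|=\dim X(\lambda_+,\ft).
\]
The morphism $Y\to X(\lambda_+,\ft)$ is injective because $\Phi_C$ is fully faithful. An injective morphism between smooth irreducible complex varieties of the same dimension is an open immersion. This proves (1), and (2) follows from \eqref{eq:points}.
\end{proof}

The image in (1) is the chart $T_L$.

\section{Cluster algebras}

\subsection{Basics on cluster algebras}
A seed $t$ consists of a cluster $x_1,\dots,x_m$ and an $m\times n$ integer matrix $B=(b_{ik})$. The top $n\times n$ block of $B$ is skew-symmetric and defines a quiver $\cQ_t$. The variables $x_{n+1},\dots,x_m$ are frozen. Let $b_k\in\Z^m$ be the $k$th column of $B$, and put $\hat y_k=x^{b_k}$. The mutation $\mu_k$, for $k\le n$, replaces $x_k$ by $x_k'=P_k/x_k$, where
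\[
P_k=\prod_{b_{ik}>0}x_i^{b_{ik}}+\prod_{b_{ik}<0}x_i^{-b_{ik}}.
\]
Note that $P_k$ does not involve $x_k$ and is a monomial times $1+\hat y_k$. Seeds are counted up to relabelling.

The \emph{upper cluster algebra} $\cU$ is the intersection of the rings $\C[x_1^{\pm1},\dots,x_m^{\pm1}]$ over all seeds of a mutation class. It contains all cluster variables. Put $X=\Spec\cU$. Inverting $x_1\cdots x_n$ in $\cU$ gives the Laurent ring, so
\[
T_t=\{x_1\cdots x_n\neq0\}\subset X
\]
is a torus. This is the cluster torus of $t$.

\begin{assumption}\label{ass}
The matrix $B$ has rank $n$, the space $X$ is a smooth affine variety, the ring $\cU$ is a unique factorization domain, and the theta functions form a basis of $\cU$.
\end{assumption}

This assumption is in force in the rest of this section and in \S\ref{sec:tori}. The rank of $B$ is invariant under mutation. By Theorem~\ref{thm:Xbeta}, the assumption holds for $X_\beta\times(\C^*)^k$, where the extra coordinates are isolated frozen variables. The first two parts of the next lemma are as in \cite{GLS}.

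\begin{lemma}\label{lem:basic}
Let $t$ be a seed and $k\le n$.
\begin{enumerate}
\item The units of $\cU$ are the nonzero scalar multiples of the Laurent monomials in $x_{n+1},\dots,x_m$.
\item The element $x_k$ is prime in $\cU$. The hypersurface $\{P_k=0\}\subset T_{\mu_k(t)}$ is a dense open subset of $D_k=\{x_k=0\}\subset X$.
\item The form $\Omega=\dlog x_1\wedge\dots\wedge\dlog x_m$ is independent of $t$ up to sign. It is regular and nowhere zero on $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element $h\in\cU$ that is invertible on $T_t$ has the form $cx^a$. In the cluster $\mu_k(t)$ it is a Laurent monomial times $P_k^{a_k}$. Since $b_k\ne0$, the polynomial $P_k$ is not a monomial, so $a_k\ge0$. Applied to a unit and its inverse, this gives (1). Applied to the factors of $x_k$, it shows that $x_k$ is irreducible, hence prime. On $T_{\mu_k(t)}$ we have $x_k=P_k/x_k'$. The zero set of $P_k$ there is nonempty and $D_k$ is irreducible, so (2) follows.

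Since $P_k$ does not involve $x_k$, mutation changes the sign of $\Omega$. Hence $\Omega$ is regular and nowhere zero on $T_t\cup\bigcup_kT_{\mu_k(t)}$. By (2), the complement of this union has codimension at least two. As $X$ is smooth, (3) follows.
\end{proof}

\subsection{Scattering diagrams and theta functions}\label{sec:theta}
Fix an initial seed, with quiver $\cQ$, and put $M=\Z^m$. Let $\pi\colon M_\R\to\R^n$ be the projection to the first $n$ coordinates. For $d\in\Z^n$ and $g\in M_\R$, put $\langle d,g\rangle=d\cdot\pi(g)$. Skew-symmetry gives $\langle d,Bd\rangle=0$. We recall four facts from \cite{GHKK}.

\begin{enumerate}
\item[(T1)] \cite[Theorem~1.13]{GHKK} The cluster scattering diagram $\fD$ can be chosen so that each wall $(\fd,f_\fd)$ has the following form. The set $\fd$ is a rational polyhedral cone of dimension $m-1$ in $d^\perp$, for a primitive $d\in\Z^n_{\ge0}$. The function is $f_\fd=(1+x^{jBd})^c$ with integers $j,c>0$. We fix such a choice.

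\item[(T2)] \cite[\S3]{GHKK} A \emph{broken line} with initial exponent $g\in M$ and generic endpoint $z$ is a piecewise linear path coming from infinity and ending at $z$. Each segment carries a monomial $cx^h$ and has velocity $-h$, and the first monomial is $x^g$. At a point where the path crosses walls in $d^\perp$, the monomial $cx^h$ is replaced by a term of $cx^h\prod f_\fd^{|\langle d,h\rangle|}$, the product being over the walls through that point. The \emph{theta function} $\tht_g$ is the sum of the last monomials, for $z$ in the positive chamber. It has the form
\begin{equation}\label{eq:pointed}
\tht_g=x^g\Bigl(1+\sum_{0\ne d\in\Z^n_{\ge0}}c_d\,x^{Bd}\Bigr).
\end{equation}
The set of theta functions does not depend on the initial seed.

\item[(T3)] \cite[Proposition~6.4]{GHKK} We have $\tht_p\tht_q=\sum_r\alpha(p,q,r)\tht_r$. Here $\alpha(p,q,r)$ is a sum over pairs of broken lines with initial exponents $p$ and $q$ whose last exponents add up to $r$. Both lines end at a fixed generic point sufficiently close to $r$. Each pair contributes the product of its two last coefficients, which is positive by (T1).

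\item[(T4)] \cite[Theorem~4.9]{GHKK} Each seed $t$ has an $m$-dimensional cone $\sigma_t\subset M_\R$, the preimage under $\pi$ of its $g$-vector cone. The functions $\tht_g$ with $g\in\sigma_t\cap M$ are the cluster monomials of $t$, with arbitrary frozen exponents. If $g$ is in the interior of $\sigma_t$, then all mutable exponents are positive.
\end{enumerate}

The \emph{cluster complex} is $\Delta^+=\bigcup_t\sigma_t$. The quiver $\cQ$ is $g$-dense when $\Delta^+$ is dense in $M_\R$. In finite type, $\Delta^+=M_\R$.

For $v\in\Z^m$, the \emph{monomial valuation} $\val_v$ is defined by $\val_v(\sum c_ax^a)=\min\{v\cdot a\mid c_a\ne0\}$.

\begin{theorem}[Valuative independence, {\cite[Theorem~1.1]{CMMM}}]\label{thm:VIT}
For $v\in\Z^m$ and any finite linear combination of theta functions,
\[
\val_v\Bigl(\sum_gc_g\tht_g\Bigr)=\min_{c_g\ne0}\val_v(\tht_g).
\]
\end{theorem}

\begin{remark}\label{rmk:finite}
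We apply this theorem only to valuations $\nu$ that are monomial in every cluster. For such $\nu$, and in finite type, there is a short proof along the lines of \cite[Proposition~9.7]{GHKK}. So our results in type $\ADE$ do not depend on \cite{CMMM}.

The integers $\nu(\hat y_{k;t})$ change under mutation by the tropical $Y$-seed rule. In finite type, the cones on which all tropical coordinates of some seed are nonnegative cover $\R^n$ \cite{FZY,GHKK}. So there is a seed $t$ with $\nu(\hat y_{k;t})\ge0$ for all $k$. Every $\tht_g$ is a cluster monomial. Hence $\tht_g=x_t^{g_t}F_g(\hat y_t)$, where $F_g$ is a polynomial with constant term $1$ and $g\mapsto g_t$ is injective \cite{FZ4,DWZ}. The part of $\tht_g$ of lowest $\nu$-degree then contains $x_t^{g_t}$, and its other terms are multiples of $x_t^{g_t}\hat y_t^{\,d}$ with $0\ne d\in\Z^n_{\ge0}$. These lowest parts are linearly independent. To see this, take a linear function that is positive on the columns of $B_t$, and look at a term $x_t^{g_t}$ of a given combination that minimizes it. So no cancellation occurs.
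\end{remark}

\subsection{Walls for acyclic quivers}
The following proposition combines known results from representation theory.

\begin{proposition}\label{prop:acyclic}
Suppose that $\cQ$ is acyclic. Then every nonempty open set $O\subset M_\R$ that meets no wall of $\fD$ meets $\Delta^+$.
\end{proposition}

\begin{proof}
We use representations of $\cQ$, or of its opposite, as the sign conventions require. For $\xi\in\R^n$, a representation $V$ is \emph{$\xi$-semistable} if $\xi\cdot\underline{\dim}V=0$ and $\xi\cdot\underline{\dim}V'\le0$ for all subrepresentations $V'$. It is \emph{$\xi$-stable} if moreover $V\neq0$ and the inequality is strict for $0\ne V'\ne V$. We need three facts.
\begin{enumerate}
\item[(i)] An open subset of $\R^n$ in which no point has a nonzero semistable representation is covered by the cones of two-term silting complexes of $\C\cQ$ \cite{Asa,BST}. For acyclic $\cQ$, these complexes are all related by mutations, and their cones are the $g$-vector cones of the seeds \cite{BMRRT,AIR}.
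\item[(ii)] The diagram $\fD$ is equivalent to the pullback under $\pi$ of the stability scattering diagram; see \cite[Theorem~1.5]{Bri} and \cite{Qin}. By \cite[Theorem~1.4]{Bri}, the wall-crossing over a very general point $\xi$ of a hyperplane sends $x_1\cdots x_n$ to
\[
x_1\cdots x_n\sum_e\chi(F_{e,\xi})\,x^{Be}.
\]
Here $F_{e,\xi}$ is the moduli space of $\xi$-semistable representations $V$ of dimension vector $e$ with a vector at each vertex, such that no proper subrepresentation $V'$ with $\xi\cdot\underline{\dim}V'=0$ contains all these vectors.
\item[(iii)] For acyclic $\cQ$, the space $F_{e,\xi}$ is smooth and projective and has no odd cohomology \cite{ER,Rei}. So $\chi(F_{e,\xi})>0$ whenever it is nonempty.
\end{enumerate}

Suppose that some $\xi\in\pi(O)$ has a nonzero semistable representation. Then it has a stable one, say $V$, of dimension vector $e$. Stability of $V$ is an open condition in the hyperplane $e^\perp\subset\R^n$. So we may take $\xi$ to be very general in this hyperplane. Any choice of vectors in $V$, not all zero, gives a point of $F_{e,\xi}$. By (ii) and (iii), the wall-crossing over $\xi$ is nontrivial. Hence $O$ meets a wall, a contradiction. Now (i) applies to $\pi(O)$.
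\end{proof}

\section{Open tori and seeds}\label{sec:tori}
An \emph{open torus} in $X$ is a Zariski open subset isomorphic to $(\C^*)^m$.

\begin{theorem}\label{thm:tori}
Under Assumption~\ref{ass}, suppose that the quiver is mutation acyclic or $g$-dense. Then every open torus in $X$ is a cluster torus.
\end{theorem}

The theorem follows from a proposition that holds for every quiver.

\begin{proposition}\label{prop:cone}
Let $T\subset X$ be an open torus. There are a sublattice $\Lambda_T\subset M$ of finite index and a nonempty open convex cone $\sigma_T\subset M_\R$ such that
\begin{enumerate}
\item $T=\{\tht_g\ne0\}$ for every $g\in\sigma_T\cap\Lambda_T$;
\item $\tht_p\tht_q=\tht_{p+q}$ for all $p,q\in\sigma_T\cap\Lambda_T$;
\item $\sigma_T$ meets no wall of $\fD$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:tori}]
Let $T$ be an open torus. In the $g$-dense case, the open set $\sigma_T$ meets $\Delta^+$ by definition. In the mutation acyclic case, choose an acyclic initial seed. Then $\sigma_T$ meets $\Delta^+$ by (3) and Proposition~\ref{prop:acyclic}.

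In both cases $\sigma_T$ meets some $\sigma_t$, and since it is open it meets the interior of $\sigma_t$. The intersection is a nonempty open cone, so it contains a point $g\in\Lambda_T$. By (T4), $\tht_g$ is a cluster monomial of $t$ in which every mutable variable occurs. Therefore $T=\{\tht_g\ne0\}=T_t$ by (1).
\end{proof}

The rest of this section proves Proposition~\ref{prop:cone}.

\subsection{Valuations of an open torus}
The following lemma is a form of the description of tropical points in \cite[\S1]{GHK}.

\begin{lemma}\label{lem:pole}
Let $D$ be a prime divisor on a smooth variety birational to $X$, and let $\nu$ be the order of vanishing along $D$. Then $\Omega$ has at most a simple pole along $D$. If it has a pole, then $\nu$ is a monomial valuation in every cluster.
\end{lemma}

\begin{proof}
Fix a cluster. After a monomial change of coordinates in $\mathrm{GL}_m(\Z)$, we have coordinates $u_1,\dots,u_m$ with $\nu(u_1)=e\ge0$ and $\nu(u_i)=0$ for $i\ge2$. Let $s$ be a local equation of $D$. At the generic point of $D$,
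\[
\pm\Omega=e\,\frac{ds}{s}\wedge\dlog u_2\wedge\dots\wedge\dlog u_m+(\text{a regular form}).
\]
So the pole is at most simple, with residue $e\,\dlog\bar u_2\wedge\dots\wedge\dlog\bar u_m$, where $\bar u_i=u_i|_D$.

If the residue is nonzero, then $e>0$ and $\bar u_2,\dots,\bar u_m$ are algebraically independent. Hence $\nu$ vanishes on every nonzero Laurent polynomial in $u_2,\dots,u_m$. Write a Laurent polynomial as $h=\sum_i u_1^ih_i(u_2,\dots,u_m)$. Its nonzero summands have the distinct valuations $ei$, so $\nu(h)$ is the least of them. Thus $\nu$ is monomial.
\end{proof}

Let $T\subset X$ be an open torus with coordinates $z_1,\dots,z_m$. For a primitive $w\in\Z^m$, let $D_w$ be the boundary divisor of the toric variety associated with $T$ and the ray $\R_{\ge0}w$. The order of vanishing along $D_w$ is
\[
\nu_w\Bigl(\sum c_az^a\Bigr)=\min\{w\cdot a\mid c_a\ne0\}.
\]

\begin{lemma}\label{lem:same}
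Each $\nu_w$ is a monomial valuation in every cluster.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}(3), $\Omega$ is regular and nowhere zero on $T$. So
\[
\Omega=c\,z^a\dlog z_1\wedge\dots\wedge\dlog z_m
\]
for some $c\in\C^*$ and $a\in\Z^m$. Its order along $D_w$ is $w\cdot a-1$. Lemma~\ref{lem:pole} gives $w\cdot a\ge0$ for all primitive $w$, so $a=0$. Therefore $\Omega$ has a pole along every $D_w$, and the second part of Lemma~\ref{lem:pole} applies.
\end{proof}

\subsection{Monomials and theta functions}

\begin{proposition}\label{prop:theta}
If $h\in\cU$ has no zero on the open torus $T$, then $h$ is a scalar multiple of a theta function.
\end{proposition}

\begin{proof}
Write $h=\sum c_g\tht_g$, and fix $g$ with $c_g\ne0$. By Lemma~\ref{lem:same} and Theorem~\ref{thm:VIT}, we have $\nu_w(\tht_g)\ge\nu_w(h)$ for every primitive $w$. The quotient $\tht_g/h$ is regular on $T$, so it is a Laurent polynomial in $z_1,\dots,z_m$. Each of its exponents $a$ satisfies $w\cdot a\ge0$ for all primitive $w$, and hence $a=0$. So $\tht_g/h$ is a nonzero constant.
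\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cone}]
Since $T$ is affine and $X$ is smooth, the complement $X\setminus T$ has pure codimension one. As $\cU$ is factorial, $T=\{f_1\cdots f_s\ne0\}$ for pairwise non-associated primes $f_1,\dots,f_s\in\cU$. By Lemma~\ref{lem:basic}(1), the group $\C[T]^*/\C^*$ is free on $f_1,\dots,f_s,x_{n+1},\dots,x_m$. It has rank $m$, so $s=n$. Put $f_i=x_i$ for $i>n$.

By Proposition~\ref{prop:theta}, after rescaling we have $f_i=\tht_{g_i}$ for some $g_i\in M$. Define $G\colon\Z^m\to M$ by $G(a)=\sum a_ig_i$, and let $S=\Z_{\ge0}^n\times\Z^{m-n}$. For $a\in S$, the function $f^a=\prod f_i^{a_i}$ lies in $\cU$ and has no zero on $T$. So it is a multiple of a theta function. Comparing leading terms in \eqref{eq:pointed} gives
\begin{equation}\label{eq:mono}
f^a=\tht_{G(a)}\qquad\text{for all }a\in S.
\end{equation}
The functions $f^a$ are distinct, so $G$ is injective on $S$. Since $S-S=\Z^m$, it is injective on $\Z^m$. Put
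\[
\Lambda_T=G(\Z^m),\qquad\sigma_T=G_\R(\R_{>0}^n\times\R^{m-n}).
\]
Then $\sigma_T\cap\Lambda_T=G(\Z_{>0}^n\times\Z^{m-n})$, and (1) and (2) follow from \eqref{eq:mono}.

To prove (3), suppose that a wall $\fd\subset d^\perp$ meets $\sigma_T$. By (T1), its function is $(1+x^b)^c$ with $c>0$, $b\ne0$ and $\langle d,b\rangle=0$. Choose $u\in\sigma_T\cap\Lambda_T$ in the relative interior of $\fd$, and $e\in\Lambda_T$ with $\langle d,e\rangle>0$. For a positive integer $k$, put
\[
p=ku+e,\qquad q=ku-2e,\qquad r=p+q+b.
\]
Take $k$ so large that $p,q\in\sigma_T$ and that
\[
r+(p+b)=3ku+2b
\]
lies in the relative interior of $\fd$. We have $\langle d,p+b\rangle=\langle d,p\rangle=\langle d,e\rangle>0$. Hence, for generic $z$ close to $r$, the ray $z+\R_{>0}(p+b)$ crosses $\fd$ transversally at a point $z'$ of its relative interior.

We exhibit two broken lines ending at $z$. The first comes in along $z'+\R_{\ge0}p$ with monomial $x^p$. At $z'$ it bends and takes the term with exponent $p+b$. This term has a positive coefficient, because $\langle d,p\rangle\ne0$ and all wall functions have nonnegative coefficients. The line then runs to $z$, and it bends nowhere else. The second is the straight ray $z+\R_{\ge0}q$ with monomial $x^q$.

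The last exponents of these lines add up to $r$, so $\alpha(p,q,r)>0$ by (T3). Since $r\ne p+q$, this contradicts (2).
\end{proof}

\begin{remark}
Factoriality cannot be dropped from Theorem~\ref{thm:tori}. The surface $\{xx'=1+y^2,\ y\ne0\}$ is a smooth cluster variety of type $\dA_1$ and of full rank. Its cluster tori are $\{x\ne0\}$ and $\{x'\ne0\}$. The formulas $x=z(y+i)$ and $x'=(y-i)/z$, for $(z,y)\in(\C^*)^2$, define a third open torus.
\end{remark}

\section{Lagrangian fillings for Legendrians of type $\ADE$}

\subsection{Tripods}\label{sec:tripods}
For $a,b,c\ge1$, let $\lambda(a,b,c)$ be the rainbow closure of $\sigma_1\sigma_2^a\sigma_1^{b-1}\sigma_2^c$. Its quiver is an orientation of the \emph{tripod} $\cQ(a,b,c)$, the tree with a central vertex and three legs of $a-1$, $b-1$ and $c-1$ further vertices. The links of type $\ADE$ are
\[
\lambda(\dA_n)=\lambda(1,1,n),\qquad\lambda(\dD_n)=\lambda(n-2,2,2),\qquad\lambda(\dE_n)=\lambda(2,3,n-3).
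\]
We use two facts from \cite[\S5.1]{ABL}. First, $\lambda(a,b,c)$ corresponds to the closure in $J^1S^1$ of $\sigma_2\sigma_1^{a+1}\sigma_2\sigma_1^{b+1}\sigma_2\sigma_1^{c+1}$. So its Legendrian isotopy class is invariant under cyclic permutations of $(a,b,c)$. Second, $\lambda(1,b,c)$ is Legendrian isotopic to $\lambda(\dA_{b+c-1})$, the standard $(2,b+c)$-torus link.

\subsection{Charts of arbitrary fillings}

\begin{theorem}\label{thm:fillings}
Suppose that $\cQ_\beta$ is mutation acyclic or $g$-dense. For every filling $L$ of $\lambda_\beta$ there is a unique seed $t$ with $T_L=T_t$. The assignment $L\mapsto t$ induces a bijection from the sheaf equivalence classes of fillings to the seeds.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:open}(1), $T_L$ is an open torus in $X_\beta$. By Theorems~\ref{thm:Xbeta} and~\ref{thm:tori}, it is a cluster torus. Distinct seeds have distinct cluster tori \cite[Proposition~5.3]{CKQ}, so $t$ is unique. The induced map is injective by the definition of sheaf equivalence. It is surjective because every cluster torus of $X_\beta$ is the chart of a filling \cite[Corollary~1.2]{CG}.
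\end{proof}

The theorem applies to every $\lambda(a,b,c)$, since trees are acyclic. It also applies to the $(4,4)$- and $(3,6)$-torus links. Their quivers have the elliptic types $\dE_7^{(1,1)}$ and $\dE_8^{(1,1)}$, which are $g$-dense by \cite{PY}.

\begin{theorem}\label{thm:ADE}
Let $\dX$ be a Dynkin diagram of type $\ADE$. The chart of every filling of $\lambda(\dX)$ is a cluster torus, and the number of fillings up to sheaf equivalence is as follows.
\[
\begin{array}{c|ccccc}
\toprule
\dX&\dA_n&\dD_n&\dE_6&\dE_7&\dE_8\\
\midrule
\text{classes}&\dfrac1{n+2}\dbinom{2n+2}{n+1}&\dfrac{3n-2}{n}\dbinom{2n-2}{n-1}&833&4160&25080\\
\bottomrule
\end{array}
\]
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:fillings}. The entries of the table are the numbers of seeds \cite{FZY,FZ2}.
\end{proof}

Here $\Delta^+=M_\R$. So the proof needs neither Proposition~\ref{prop:acyclic} nor part (3) of Proposition~\ref{prop:cone}, and Remark~\ref{rmk:finite} replaces Theorem~\ref{thm:VIT}.

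Without any hypothesis on the quiver we obtain the following.

\begin{corollary}\label{cor:general}
Let $\lambda_\beta$ be any positive braid link. The chart of each filling is the nonvanishing locus of a theta function, so there are at most countably many charts. If every nonempty open set missing the walls of $\fD$ meets $\Delta^+$, then the conclusion of Theorem~\ref{thm:fillings} holds for $\lambda_\beta$.
\end{corollary}

\begin{proof}
The first claim is Proposition~\ref{prop:cone}(1). The proof of Theorem~\ref{thm:tori} uses the hypothesis on the quiver only to show that $\sigma_T$ meets $\Delta^+$. With Proposition~\ref{prop:cone}(3), this gives the second claim.
\end{proof}

Two questions remain between these results and the full conjecture, and we do not know the answer to either.

\begin{question}
Does the condition in Corollary~\ref{cor:general} hold for every positive braid?
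\end{question}

\begin{question}
Are sheaf equivalent fillings Hamiltonian isotopic?
\end{question}

By Theorem~\ref{thm:ADE}, a positive answer to the second question for $\lambda(\dX)$ is equivalent to Casals' conjecture for that link.

\section{Lagrangian cobordisms between Legendrians of type $\ADE$}

\subsection{Cobordisms and subquivers}

\begin{theorem}\label{thm:cob}
Suppose that there is a cobordism from $\lambda_{\beta_-}$ to $\lambda_{\beta_+}$, and that $\cQ_{\beta_+}$ is mutation acyclic or $g$-dense. Then, after reversing all arrows in some of its connected components, $\cQ_{\beta_-}$ is a full subquiver of a quiver mutation equivalent to $\cQ_{\beta_+}$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:open}(2), we may regard $Y=X_{\beta_-}\times(\C^*)^k$ as an open subset of $X=X_{\beta_+}\times(\C^*)^j$. Both varieties satisfy Assumption~\ref{ass}. Let $u_1,\dots,u_m$ be the initial cluster of $Y$, with mutable variables $u_1,\dots,u_r$ and exchange matrix $(a_{il})$. Let $T\subset Y$ be its cluster torus. Then $T$ is an open torus in $X$. By Theorem~\ref{thm:tori}, $T=T_t$ for a seed $t$ of $X$, say with cluster $x_1,\dots,x_m$ and exchange matrix $(b_{il})$.

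By Lemma~\ref{lem:basic}(2), the irreducible components of $Y\setminus T$ are $E_l=\{u_l=0\}$ for $l\le r$. The closure of $E_l$ in $X$ is a component of $X\setminus T$. After relabelling $t$, it is $\{x_l=0\}$. Thus both $u_i$ and $x_i$ have order $\delta_{il}$ along $E_l$, for all $i\le m$ and $l\le r$.

Fix $l\le r$. Let $R_l\subset\C[T]$ be the span of the units of $\C[T]$ that have order zero along $E_l$. Then
\[
R_l=\C[u_i^{\pm1}\mid i\ne l]=\C[x_i^{\pm1}\mid i\ne l].
\]
Let $I_l\subset R_l$ be the ideal of elements vanishing along $E_l$, and let $a_l$ and $b_l$ denote the $l$th columns of the two matrices. These columns are nonzero, so the binomials $1+u^{a_l}$ and $1+x^{b_l}$ are squarefree. Lemma~\ref{lem:basic}(2), applied to $Y$ and to $X$, shows that each of them generates $I_l$. Hence
\[
1+u^{a_l}=h\,(1+x^{b_l})
\]
for a unit $h\in R_l$. Each side is a sum of two non-proportional units of $\C[T]$, and such a decomposition is unique. So $u^{a_l}=x^{\varepsilon_lb_l}$ with $\varepsilon_l=\pm1$.

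Taking orders along $E_i$ gives $a_{il}=\varepsilon_lb_{il}$ for all $i,l\le r$. Both matrices are skew-symmetric in this range, so $\varepsilon_i=\varepsilon_l$ whenever $a_{il}\ne0$. Therefore $\varepsilon$ is constant on each component of $\cQ_{\beta_-}$, and the theorem follows.
\end{proof}

\subsection{Cobordisms and Dynkin subdiagrams}
The next lemma is the facet argument of \cite{FZY}, which also drives the induction in \cite{ABL}.

\begin{lemma}\label{lem:sub}
Let $\dY$ be a disjoint union of diagrams of type $\ADE$, and let $\cQ$ be mutation equivalent to an orientation of $\dY$. Then every full subquiver of $\cQ$ is mutation equivalent to an orientation of a full subdiagram of $\dY$.
\end{lemma}

\begin{proof}
By induction, it suffices to delete one vertex $k$. Take a seed with quiver $\cQ$. In finite type, its cluster variable $x_k$ also belongs to a seed whose quiver is a bipartite orientation of $\dY$ \cite{FZY,FZ4}. The seeds containing $x_k$ are the vertices of a facet of the generalized associahedron. They are therefore connected by mutations at vertices other than $k$ \cite{FZY,FZ2}. Such mutations commute with deleting $k$.
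\end{proof}

\begin{theorem}\label{thm:cobADE}
Let $\dX$ and $\dY$ be Dynkin diagrams of type $\ADE$. There is a cobordism from $\lambda(\dX)$ to $\lambda(\dY)$ if and only if $\dX$ is isomorphic to a full subdiagram of $\dY$.
\end{theorem}

\begin{proof}
Suppose that a cobordism exists. By Theorem~\ref{thm:cob} and Lemma~\ref{lem:sub}, an orientation of $\dX$ is mutation equivalent to an orientation of a full subdiagram $\dY'\subset\dY$. Mutation equivalent Dynkin quivers have isomorphic underlying diagrams \cite{FZ2}, so $\dX\cong\dY'$.

Conversely, write $\lambda(\dY)=\lambda(a,b,c)$ as in \S\ref{sec:tripods}. Every connected full subdiagram of $\cQ(a,b,c)$ is isomorphic to one containing the central vertex. So $\dX\cong\cQ(a',b',c')$ with $a'\le a$, $b'\le b$ and $c'\le c$. The braid word of $\lambda(a',b',c')$ is obtained from that of $\lambda(a,b,c)$ by deleting letters. Pinching the corresponding crossings gives a cobordism from $\lambda(a',b',c')$ to $\lambda(a,b,c)$ \cite{EHK,GSW}.

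It remains to see that $\lambda(a',b',c')$ is Legendrian isotopic to $\lambda(\dX)$. If $\dX$ has type $\dA$, then one of $a',b',c'$ equals $1$, and the two facts in \S\ref{sec:tripods} apply. If $\dX=\dD_k$, then $(a',b',c')$ is a cyclic permutation of $(k-2,2,2)$. If $\dX=\dE_k$, then $\dY$ has type $\dE$ and $(a',b',c')=(2,3,k-3)$. A Legendrian isotopy induces a cobordism, which completes the proof.
\end{proof}

For example, there is no cobordism from $\lambda(\dD_4)$ to any $\lambda(\dA_n)$, and none from $\lambda(\dE_6)$ to any $\lambda(\dD_n)$, however large $n$ is.

\begin{thebibliography}{99}

\bibitem{AIR} T.~Adachi, O.~Iyama and I.~Reiten, $\tau$-tilting theory, \emph{Compos. Math.} 150 (2014).

\bibitem{ABL} B.~H.~An, Y.~Bae and E.~Lee, Lagrangian fillings for Legendrian links of finite type, arXiv:2101.01943.

\bibitem{ABL2} B.~H.~An, Y.~Bae and E.~Lee, Lagrangian fillings for Legendrian links of finite or affine Dynkin type, arXiv:2201.00208.

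\bibitem{Asa} S.~Asai, The wall-chamber structures of the real Grothendieck groups, \emph{Adv. Math.} 381 (2021).

\bibitem{Bri} T.~Bridgeland, Scattering diagrams, Hall algebras and stability conditions, \emph{Algebr. Geom.} 4 (2017).

\bibitem{BST} T.~Br\"ustle, D.~Smith and H.~Treffinger, Wall and chamber structure for finite-dimensional algebras, \emph{Adv. Math.} 354 (2019).

\bibitem{BMRRT} A.~Buan, R.~Marsh, M.~Reineke, I.~Reiten and G.~Todorov, Tilting theory and cluster combinatorics, \emph{Adv. Math.} 204 (2006).

\bibitem{CKQ} P.~Cao, B.~Keller and F.~Qin, The valuation pairing on an upper cluster algebra, \emph{J. Reine Angew. Math.} 806 (2024).

\bibitem{Cas22} R.~Casals, Lagrangian skeleta and plane curve singularities, arXiv:2009.06737.

\bibitem{Cas26} R.~Casals, Algebraic and geometric aspects of Demazure weaves, arXiv:2611.17155.

\bibitem{CG} R.~Casals and H.~Gao, A Lagrangian filling for every cluster seed, \emph{Invent. Math.} 237 (2024).

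\bibitem{CGGLSS} R.~Casals, E.~Gorsky, M.~Gorsky, I.~Le, L.~Shen and J.~Simental, Cluster structures on braid varieties, \emph{J. Amer. Math. Soc.} 38 (2025).

\bibitem{CW} R.~Casals and D.~Weng, Microlocal theory of Legendrian links and cluster algebras, \emph{Geom. Topol.} 28 (2024).

\bibitem{Cha} B.~Chantraine, Lagrangian concordance of Legendrian knots, \emph{Algebr. Geom. Topol.} 10 (2010).

\bibitem{CMMM} M.-W.~Cheung, T.~Magee, T.~Mandel and G.~Muller, Valuative independence and cluster theta reciprocity, arXiv:2505.09585.

\bibitem{DWZ} H.~Derksen, J.~Weyman and A.~Zelevinsky, Quivers with potentials and their representations II, \emph{J. Amer. Math. Soc.} 23 (2010).

\bibitem{EHK} T.~Ekholm, K.~Honda and T.~K\'alm\'an, Legendrian knots and exact Lagrangian cobordisms, \emph{J. Eur. Math. Soc.} 18 (2016).

\bibitem{EP} Y.~Eliashberg and L.~Polterovich, Local Lagrangian 2-knots are trivial, \emph{Ann. of Math.} 144 (1996).

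\bibitem{ER} J.~Engel and M.~Reineke, Smooth models of quiver moduli, \emph{Math. Z.} 262 (2009).

\bibitem{FZ2} S.~Fomin and A.~Zelevinsky, Cluster algebras II: finite type classification, \emph{Invent. Math.} 154 (2003).

\bibitem{FZY} S.~Fomin and A.~Zelevinsky, $Y$-systems and generalized associahedra, \emph{Ann. of Math.} 158 (2003).

\bibitem{FZ4} S.~Fomin and A.~Zelevinsky, Cluster algebras IV: coefficients, \emph{Compos. Math.} 143 (2007).

\bibitem{GSW} H.~Gao, L.~Shen and D.~Weng, Augmentations, fillings, and clusters, arXiv:2008.10793.

\bibitem{GLS} C.~Geiss, B.~Leclerc and J.~Schr\"oer, Factorial cluster algebras, \emph{Doc. Math.} 18 (2013).

\bibitem{Gro} M.~Gromov, Pseudo holomorphic curves in symplectic manifolds, \emph{Invent. Math.} 82 (1985).

\bibitem{GHK} M.~Gross, P.~Hacking and S.~Keel, Birational geometry of cluster algebras, \emph{Algebr. Geom.} 2 (2015).

\bibitem{GHKK} M.~Gross, P.~Hacking, S.~Keel and M.~Kontsevich, Canonical bases for cluster algebras, \emph{J. Amer. Math. Soc.} 31 (2018).

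\bibitem{HK} P.~Hacking and A.~Keating, Symplectomorphisms of some Weinstein 4-manifolds, arXiv:2112.06797.

\bibitem{Hug} J.~Hughes, Weave-realizability for $D$-type, \emph{Algebr. Geom. Topol.} 23 (2023).

\bibitem{JT} X.~Jin and D.~Treumann, Brane structures in microlocal sheaf theory, arXiv:1704.04291.

\bibitem{KY} S.~Keel and T.~Y.~Yu, The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus, \emph{Ann. of Math.} 198 (2023).

\bibitem{Li} W.~Li, Lagrangian cobordism functor in microlocal sheaf theory I, arXiv:2108.10914.

\bibitem{Pan} Y.~Pan, Exact Lagrangian fillings of Legendrian $(2,n)$ torus links, \emph{Pacific J. Math.} 289 (2017).

\bibitem{PY} P.-G.~Plamondon and T.~Yurikusa, Tame algebras have dense $\mathbf g$-vector fans, with an appendix by B.~Keller, arXiv:2007.04215.

\bibitem{Qin} F.~Qin, Bases for upper cluster algebras and tropical points, \emph{J. Eur. Math. Soc.} 26 (2024).

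\bibitem{Rei} M.~Reineke, The Harder--Narasimhan system in quantum groups and cohomology of quiver moduli, \emph{Invent. Math.} 152 (2003).

\bibitem{SW} L.~Shen and D.~Weng, Cluster structures on double Bott--Samelson cells, \emph{Forum Math. Sigma} 9 (2021).

\bibitem{STWZ} V.~Shende, D.~Treumann, H.~Williams and E.~Zaslow, Cluster varieties from Legendrian knots, \emph{Duke Math. J.} 168 (2019).

\bibitem{Tho} B.~Thomson, The Legendrian Hopf link has exactly two Lagrangian fillings, arXiv:2506.15111.

\end{thebibliography}

\end{document}
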